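\documentclass[11pt,reqno]{amsart}

\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\F}{\mathbb F}
\newcommand{\Fb}{\overline F}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ind}{\mathbf 1}

\title[The Ramsey property of Kloosterman graphs]{A Rank Proof of the Ramsey Property of Kloosterman Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F=\F_{2^n}$, and let $\Gamma_n$ be the graph on $F$ in which distinct $x,y$ are adjacent when
\[
 \Tr_{F/\F_2}\bigl((x+y)^{-1}\bigr)=1.
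\]
This is a counterpart of the Paley graph in characteristic two. Its spectrum is given by Kloosterman sums, and Weil's estimate bounds its cliques and independent sets by $O(2^{n/2})$. We prove that for prime $n$ they have at most $2^{O(n^{3/4})}$ vertices, and we prove the same bound for homogeneous pairs of sets. Thus $\Gamma_n$ has the Ramsey property that is conjectured for Paley graphs. For arbitrary $n$ with least prime factor $\ell$, the independence number is $2^{n/\ell+O(n^{3/4})}$.

More generally, fix a prime $p$, and let $f(X,Y)$ be a rational function of bounded degree over $\F_{p^n}$ with a pole of order prime to $p$ along a curve that is neither horizontal nor vertical. We show that $\Tr f(a,b)$ takes every value on every product $A\times B$ with $|A|,|B|\ge p^{n/\ell+Cn^{3/4}}$. The proof clears the denominators of the trace with about $\sqrt n$ Frobenius conjugates and compares matrix ranks.
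\end{abstract}

\maketitle

\section{Introduction}

Many questions in finite-field arithmetic and cryptography ask how much additive structure can survive inversion. Kloosterman sums measure this for large sets. Weil's estimate gives a good answer for sets with more than about $\sqrt q$ elements in a field of order $q$, and it says almost nothing about smaller ones.

Hollmann and Xiang \cite{HX}, in their study of Kloosterman-sum identities, considered maps
\begin{equation}\label{eq:klmap}
 x\longmapsto L_1(x)+L_2(x^{-1}),
\end{equation}
with $L_1,L_2$ linearized over $\F_2$, that carry the trace-one hyperplane $\mathcal T_1\subset\F_{2^n}$ bijectively onto a trace fiber. Y.~Li \cite{YLi} recently proved their two conjectures and so classified these maps. That work concerns inversion on a hyperplane. Here we treat inversion on small subspaces and, more generally, on difference sets of arbitrary small sets.

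The basic object is the Cayley graph $\Gamma_n$ on the additive group of $\F_q$, $q=2^n$, with connection set $\mathcal T_1^{-1}$. We call it the \emph{Kloosterman graph}. It has degree $q/2$, and its other eigenvalues are
\[
 -\frac12\Bigl(1+\sum_{x\ne0}(-1)^{\Tr(ax+x^{-1})}\Bigr),\qquad a\in\F_q^*.
\]
In a Paley graph, adjacency records whether $T^2=x-y$ is solvable. In $\Gamma_n$ it records whether $T^2+T=(x-y)^{-1}$ is solvable. Thomason \cite{Th} proposed a closely related self-complementary graph, and a tournament for odd $n$, as a substitute for the Paley graph in characteristic two. For the Paley graph itself, the following folklore problem is recalled in \cite{HP}.

\begin{conjecture}[Paley graph conjecture, weak form]\label{conj:paley}
Let $\varepsilon>0$, let $p$ be a sufficiently large prime, and let $\chi$ be a nontrivial multiplicative character of $\F_p$. If $A,B\subseteq\F_p$ and $|A|,|B|>p^\varepsilon$, then $\chi$ is not constant on $A+B$.
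\end{conjecture}

This would give Paley graphs of prime order clique number $p^{o(1)}$. Hanson and Petridis \cite{HP} improved the constant in the classical bound $\sqrt p$, and Cochrane \cite{Co} has very recently proved the conjecture for $\varepsilon>2/5$. For $\Gamma_n$ we know of no bound better than the spectral bound $O(\sqrt q)$. Reciprocals of subspaces were studied by Mattarei \cite{Ma} and by Kolomeec and Bykov \cite{KB}, but we are not aware of an earlier proof that $\Tr(x^{-1})$ is nonconstant on all subspaces of dimension, say, $n/10$ for large prime $n$.

From now on $n\ge2$, and $\ell$ is the least prime factor of $n$. The largest proper subfield of $\F_{p^n}$ has $p^{n/\ell}$ elements. Our first result proves the analogue of Conjecture~\ref{conj:paley} for $\Gamma_n$, for every $\varepsilon>0$, and identifies the exact cost of subfields.

\begin{theorem}[Ramsey theorem]\label{thm:ramsey}
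There is an absolute constant $C$ such that, whenever $A,B\subseteq\F_{2^n}$ satisfy
\[
 |A|\ge2^{n/\ell+Cn^{3/4}},\qquad |B|\ge2^{C\sqrt n},
\]
the function $\Tr((a+b)^{-1})$ takes both values on pairs $a\in A$, $b\in B$ with $a\ne b$. Consequently:
\begin{enumerate}[label=\textup{(\roman*)}]
 \item for prime $n$, all cliques and independent sets of $\Gamma_n$ have size $2^{O(n^{3/4})}=q^{o(1)}$;
 \item for every $n$, the independence number of $\Gamma_n$ is $2^{n/\ell+O(n^{3/4})}$.
\end{enumerate}
\end{theorem}

For prime $n$, one bit of one field inversion therefore defines a bipartite Ramsey graph, or two-source disperser, for sublinear entropy. Purpose-built constructions have better parameters: see \cite{FW} for graphs and \cite{BRSW,XLi} for bipartite graphs. Lewko \cite{Le} has also given algebraic two-source extractors for every constant entropy rate. The interest of Theorem~\ref{thm:ramsey} is that it applies to a given graph of Paley type.

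The theorem is a case of a statement about rational functions in any characteristic. Let
\[
 F=\F_{p^n},\qquad \Tr=\Tr_{F/\F_p},
\]
and let $\Fb$ be an algebraic closure of $F$. The \emph{degree} of a polynomial in $X,Y$ will mean the larger of its two partial degrees. Write $f\in F(X,Y)$ in lowest terms as $N/E$. We say that $f$ has degree at most $d$ if $N$ and $E$ do. We call $f$ \emph{admissible} if $E$ has an irreducible factor $\gamma\in\Fb[X,Y]$ that involves both variables and has multiplicity prime to $p$.

\begin{theorem}[General rank theorem]\label{thm:rank}
For each prime $p$ and each $d\ge1$ there is a constant $C=C(p,d)$ with the following property. Let $f=N/E\in F(X,Y)$ be admissible of degree at most $d$. Let $H\subset F$ be an affine $\F_p$-subspace of codimension $J$, where $1\le J\le n^{1/4}$. Let $\rho\ge J\sqrt n$, and let $A,B\subseteq F$ satisfy
\begin{equation}\label{eq:sizes}
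 |A|\ge p^{n/\ell+C\sqrt{\rho n}},\qquad |B|\ge p^{C\rho}.
\end{equation}
Then every matrix $I:A\times B\to F$ such that
\[
 I(a,b)=\ind_H\bigl(f(a,b)\bigr)\qquad\text{whenever }E(a,b)\ne0
\]
has rank at least $p^\rho$. In particular, $f(a,b)\in H$ for some $(a,b)\in A\times B$ with $E(a,b)\ne0$.
\end{theorem}

Taking $J=1$ and $\rho=\sqrt n$ shows that $\Tr f$ takes every value on $A\times B$. Some hypothesis on the poles is needed: $\Tr(ab)$ vanishes on a product of orthogonal subspaces, and $\Tr(g^p-g)$ vanishes wherever $g$ is defined. We record two applications. The first returns to the maps \eqref{eq:klmap}.

\begin{corollary}[Kloosterman maps on small subspaces]\label{cor:maps}
There is a constant $C=C(p)$ such that the following holds. Let $a_0+V\subseteq F$ be an affine $\F_p$-subspace of dimension at least $n/\ell+Cn^{3/4}$, and let $L_1,L_2:F\to F$ be $\F_p$-linear. Then the affine hull of
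\[
 \{L_1(x)+L_2(x^{-1}):x\in a_0+V,\ x\ne0\}
\]
is $L_1(a_0)+L_1(V)+L_2(F)$.
\end{corollary}

In particular, if \eqref{eq:klmap} sends such a subspace into a trace fiber, then $\Tr\circ L_2=0$. This is the even-weight condition in the definition of Hollmann and Xiang. The case $L_1=0$ says that $\Tr(x^{-1})$ is an affine disperser for dimension $O(n^{3/4})$ when $n$ is prime; compare the algebraic constructions of Ben-Sasson and Kopparty \cite{BK}.

\begin{corollary}[Thomason's tournaments]\label{cor:thomason}
Let $n$ be odd, and let $a\in\F_{2^n}$ have trace one. In Thomason's tournament on $\F_{2^n}\cup\{\infty\}$, in which $x\to y$ when $\Tr\bigl((xy+x+a)/(x+y)\bigr)=0$, every transitive subtournament has at most $2^{n/\ell+O(n^{3/4})}$ vertices.
\end{corollary}

Here is the idea of the proof for $f=1/(X-Y)$. Write $\Tr f=\sum_t(X-Y)^{-p^t}$, and cut the $n$ exponents $t$ into blocks of length about $\sqrt n$. The denominators in one block are cleared by a single conjugate $(X-Y)^{p^s}=X^{p^s}-Y^{p^s}$, which has rank two. After multiplication by all these conjugates, each block becomes a matrix of rank $p^{O(\sqrt n)}$. We make one block longer than the others and show that its rank is too large to be cancelled. The difficulty is that, on an arbitrary product $A\times B$, the other multipliers could destroy this rank. We show that each can be placed so that it lowers the rank by at most a constant factor. Otherwise many points of $A$ would satisfy an equation $\Phi(a,a^{p^s})=0$ of small degree, and we bound the number of solutions of such an equation.

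Several ingredients have predecessors. Multiplication of $\Tr(x^{-1})$ by about $\sqrt n$ conjugates of $x$ is the device by which Nawaz, Gong and Gupta \cite{NGG} showed that this function has algebraic immunity $O(\sqrt n)$; see also \cite{FG}. Differentiating a trace polynomial to isolate one term is familiar from Stepanov's method and is used in \cite[Lemma~2.1]{YLi}. Lemma~\ref{lem:zeros} is related to the twisted Schwartz--Zippel lemma of Breuillard, Green and Tao \cite[Lemma~B.1]{BGT}, which treats square roots of Frobenius. Lemma~\ref{lem:growth} uses Petridis's proof of Pl\"unnecke's inequality \cite{Pe}, which Lecouvey \cite{Lec} transferred to subspaces.

Section~\ref{sec:ranks} collects elementary facts on rank. Section~\ref{sec:long} bounds the rank of the long blocks from below, and Section~\ref{sec:zeros} counts points on twisted curves. The multipliers are chosen in Section~\ref{sec:growth}. All the results above are then proved in Section~\ref{sec:completion}.

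\section{Ranks of matrices and polynomials}\label{sec:ranks}

We view functions $A\times B\to F$ as matrices. All products and powers of matrices are entrywise. Thus
\begin{equation}\label{eq:rankrules}
 \rk(M+M')\le\rk M+\rk M',\qquad
 \rk(MM')\le\rk M\cdot\rk M',\qquad
 \rk(M^p)=\rk M.
\end{equation}
Let $\mathbf X,\mathbf Y$ be two tuples of variables. The \emph{rank} of $g\in\Fb[\mathbf X,\mathbf Y]$ is the least $k$ for which $g=\sum_{i=1}^ku_i(\mathbf X)v_i(\mathbf Y)$. This is the rank of the coefficient matrix of $g$, and it also obeys \eqref{eq:rankrules}.

Define the Hasse derivatives $\partial_i$ on $\Fb(X,Y)$ by
\[
 u(X+T,Y)=\sum_{i\ge0}(\partial_iu)T^i.
\]
The definition gives the Leibniz rule $\partial_i(uv)=\sum_j\partial_ju\,\partial_{i-j}v$ and the formula
\begin{equation}\label{eq:hasse}
 \partial_i(u^{p^t})=
 \begin{cases}
  (\partial_{i/p^t}u)^{p^t},&p^t\mid i,\\
  0,&\text{otherwise}.
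 \end{cases}
\end{equation}
Along any irreducible curve, $\partial_i$ creates no pole and lowers the order by at most $i$.

If the variables are given positive integer weights, the \emph{initial form} of a nonzero polynomial is the sum of its terms of least weight.

\begin{lemma}[Operations on rank]\label{lem:ranks}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
 \item Translating the variables, taking a Hasse derivative in one variable, and passing to the initial form do not increase the rank of a polynomial.
 \item The rank of a product of polynomials in disjoint sets of variables is the product of their ranks.
 \item If $g\in F[X,Y]$ has degree less than $D$, then $\rk g\le D$. Its rank as a matrix on $A\times B$ is at most $\rk g$, with equality if $|A|,|B|\ge D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Translations and derivatives act separately on the factors $u_i$ and $v_i$. For the initial form, multiply each variable of weight $k$ by $\epsilon^k$, where $\epsilon$ is an indeterminate, and divide by the lowest power of $\epsilon$. This rescales the rows and columns of the coefficient matrix. Setting $\epsilon=0$ gives the initial form, and specialization cannot raise the rank.

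In (b) the coefficient matrix is a Kronecker product. In (c) the matrix of values is the coefficient matrix multiplied on each side, in the ordinary sense, by a Vandermonde matrix.
\end{proof}

\section{The rank of long partial traces}\label{sec:long}

Fix an admissible $f=N/E$ of degree at most $d$. Let $\gamma$ be a factor of $E$ as in the definition, and let $e$ be its multiplicity. For an integer $J\ge1$, put
\begin{equation}\label{eq:rc}
 r=J(p-1),\qquad c=r+2d.
\end{equation}
Then $J\le c$ and $p^c>\max(r,2d)$. Let $G\ge2c+2$ be an integer. For $\mu\in F^*$ define
\begin{equation}\label{eq:W}
 W_\mu=E^{p^c+p^G}\sum_{t=1}^{G-c}(\mu f)^{p^t}.
\end{equation}
This is a polynomial of degree at most $2dp^G<p^{G+c}$.

Since $\gamma$ is not a $p$th power, one of its first partial derivatives is nonzero. The rank of a polynomial is symmetric in $X$ and $Y$, so in this section we may assume that $\partial_1\gamma\ne0$.

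\begin{lemma}[Isolation of one conjugate]\label{lem:isolate}
Put $Q=p^{c+1}$. There are an operator
\[
 \mathcal D=\sum_{i=0}^{p}U_i\,\partial_{Q-ip^c},\qquad U_i\in\Fb[X,Y],\quad\rk U_i\le pd+1,
\]
a point $(x_0,y_0)\in\Fb^2$, weights for $X$ and $Y$, and a polynomial $\Omega$ of rank at least $p^{G-2c-1}$, such that for every $\mu\in F^*$ the initial form of
\[
 (\mathcal DW_\mu)(x_0+X,y_0+Y)
\]
is $\mu^Q\Omega$.
\end{lemma}

\begin{proof}
Let $R$ be the product of the distinct irreducible factors of $E$ over $\Fb$. For $0\le i\le p$, the function $ER^p\partial_i(1/E)$ is a polynomial of degree at most $pd$ in $X$. Let $U_i$ be its $p^c$th power, so that $\rk U_i\le pd+1$. By the Leibniz rule and \eqref{eq:hasse},
\[
 \mathcal Dg=(ER^p)^{p^c}\,\partial_Q\bigl(g/E^{p^c}\bigr).
\]
As $p^G>Q$, the operator $\partial_Q$ commutes with multiplication by $E^{p^G}$. It also annihilates $(\mu f)^{p^t}$ for $t>c+1$. Therefore
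\begin{equation}\label{eq:DW}
 \mathcal DW_\mu=\sum_{t=1}^{c+1}\mu^{p^t}\,(ER^p)^{p^c}E^{p^G}\bigl(\partial_{p^{c+1-t}}f\bigr)^{p^t}.
\end{equation}
Along a factor of $E$ of multiplicity $e'$, the $t$th summand has order at least
\[
 (e'+p)p^c+e'p^G-(e'p^t+Q)=e'(p^G+p^c-p^t)>0.
\]
Hence every summand is a polynomial. Because $p\nmid e$ and $\gamma\nmid\partial_1\gamma$, we have $\ord_\gamma\partial_1f=-e-1$. The summand with $t=c+1$ thus has order exactly
\[
 k=ep^G-e(p-1)p^c
\]
along $\gamma$, and the others have larger order. It follows that
\[
 \mathcal DW_\mu=\gamma^k(\mu^Qv+\gamma v_\mu),
\]
where $v,v_\mu$ are polynomials, $v$ is independent of $\mu$, and $\gamma\nmid v$.

Choose a point $(x_0,y_0)$ of the curve $\gamma=0$ at which $v\,\partial_1\gamma\ne0$. Since $\gamma$ is irreducible and involves $Y$, the polynomial $\gamma(x_0,y_0+Y)$ is nonzero. Let $\eta Y^j$ be its lowest term; then $j\ge1$. Give $X$ weight $j$ and $Y$ weight $1$. The initial form of $\gamma(x_0+X,y_0+Y)$ is then $\xi X+\eta Y^j$ with $\xi\eta\ne0$. So the assertion on initial forms holds with
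\[
 \Omega=v(x_0,y_0)\,(\xi X+\eta Y^j)^k.
\]
Distinct monomials of $\Omega$ have distinct exponents in $X$ and distinct exponents in $Y$. Thus $\rk\Omega$ is the number of these monomials. By Lucas's theorem this number is $\prod_i(k_i+1)$, where the $k_i$ are the base-$p$ digits of $k$. Since $0<e(p-1)p^c<p^{2c+1}$, we have $k_i=p-1$ for $2c+1\le i<G$. This gives $\rk\Omega\ge p^{G-2c-1}$.
\end{proof}

The indicator function of a subspace of codimension $J$ is a product of $r$ traces. We therefore need $r$ long blocks at once.

\begin{proposition}[Rank of the main term]\label{prop:main}
Let $\lambda_1,\ldots,\lambda_J\in F$ be linearly independent over $\F_p$, and let $\mu_1,\ldots,\mu_r$ list each of them $p-1$ times. Put $\tau=r(G+2c)$. There are integers
\begin{equation}\label{eq:tj}
 t_j\in(j-1)(G+2c)+\{0,1,\ldots,J-1\}\qquad(1\le j\le r)
\end{equation}
such that the polynomial
\begin{equation}\label{eq:g}
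 g=\sum_{\pi\in\mathfrak S_r}\prod_{j=1}^rW_{\mu_{\pi(j)}}^{\,p^{t_j}}
\end{equation}
has degree less than $p^\tau$ and satisfies
\[
 \rk g\ge\bigl((p+1)(pd+1)\bigr)^{-r}p^{r(G-2c-1)}.
\]
\end{proposition}

\begin{proof}
Write $\mu_h=\lambda_{\iota(h)}$, and consider the multilinear form
\[
 (z_1,\ldots,z_r)\longmapsto\sum_{\pi\in\mathfrak S_r}\prod_{j=1}^rz_j\bigl(\iota(\pi(j))\bigr),\qquad z_j\in F^J.
\]
It is nonzero: if $z_j$ is the $\iota(j)$th standard basis vector, its value is $((p-1)!)^J$. By the Moore determinant \cite[Lemma~3.51]{LN}, the vectors $(\lambda_1^{p^t},\ldots,\lambda_J^{p^t})$ for any $J$ consecutive values of $t$ form a basis of $F^J$. We can therefore choose the $t_j$ as in \eqref{eq:tj} so that
\[
 \omega=\sum_{\pi\in\mathfrak S_r}\prod_{j=1}^r\mu_{\pi(j)}^{Qp^{t_j}}\ne0.
\]

Let a superscript $[t]$ mean that all coefficients are raised to the power $p^t$. Introduce new variables, and put
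\[
 \widetilde g=\sum_{\pi\in\mathfrak S_r}\prod_{j=1}^rW_{\mu_{\pi(j)}}^{[t_j]}(X_j,Y_j).
\]
Then $g$ is obtained from $\widetilde g$ by substituting $X_j=X^{p^{t_j}}$ and $Y_j=Y^{p^{t_j}}$. Each exponent in $\widetilde g$ is less than $p^{G+c}$, while $t_{j+1}-t_j\ge G+c$. The substitution thus sends distinct monomials to distinct monomials, and $\rk g=\rk\widetilde g$. It also gives $\deg g<p^{t_r+G+c}\le p^\tau$.

For each $j$, apply $\mathcal D^{[t_j]}$ in the variables $X_j,Y_j$. Each application multiplies the rank by at most $(p+1)(pd+1)$. Now translate $(X_j,Y_j)$ by $(x_0^{p^{t_j}},y_0^{p^{t_j}})$, and give each pair the weights of Lemma~\ref{lem:isolate}. The initial form of the resulting polynomial is
\[
 \omega\prod_{j=1}^r\Omega^{[t_j]}(X_j,Y_j),
\]
which has rank $(\rk\Omega)^r$. Lemma~\ref{lem:ranks} completes the proof.
\end{proof}

\section{Points on a twisted plane curve}\label{sec:zeros}

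The next lemma is the only place where the factorization of $n$ matters. Its bound does not depend on $s$.

\begin{lemma}[Twisted zero bound]\label{lem:zeros}
Let $0<s<n$, and let $L$ be an integer with $2\le L\le\ell$. Let $\Phi\in\Fb[X,Y]$ be nonzero of degree at most $\Delta$, where $\Delta\ge1$, and suppose that
\begin{equation}\label{eq:degcond}
 \deg_X\Phi<p^s,\qquad \deg_Y\Phi<p^{n-s}.
\end{equation}
Then
\[
 \#\{a\in F:\Phi(a,a^{p^s})=0\}\le(2\Delta)^{L+1}p^{n/L}.
\]
\end{lemma}

\begin{proof}
There are at most $2\Delta$ irreducible factors of $\Phi$, and each satisfies the hypotheses. It is therefore enough to prove the bound $(2\Delta)^Lp^{n/L}$ for irreducible $\Phi$. If $\Phi$ involves only one variable, there is at most one solution. Assume that it involves both.

By Dirichlet's approximation theorem there are integers $k,j$ with
\[
 1\le k<L,\qquad ks\equiv j\pmod n,\qquad |j|\le n/L.
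\]
Put $\Phi_i=\Phi^{[is]}$. Consider the following $k+1$ equations in $X_0,\ldots,X_k$:
\begin{equation}\label{eq:system}
 \Phi_i(X_i,X_{i+1})=0\quad(0\le i<k),\qquad X_k=X_0^{p^j}.
\end{equation}
For $j<0$ the last equation is read as $X_k^{p^{-j}}=X_0$. Each $a\in F$ with $\Phi(a,a^{p^s})=0$ gives the solution $X_i=a^{p^{is}}$. If \eqref{eq:system} has finitely many solutions over $\Fb$, then B\'ezout's theorem bounds their number by $(2\Delta)^kp^{|j|}$, which suffices.

Suppose instead that the solution set contains an irreducible curve. Let $\mathcal K$ be its function field, and let $x_0,\ldots,x_k\in\mathcal K$ be the coordinate functions. Each $\Phi_i$ is irreducible and involves both variables, so $x_i$ is constant if and only if $x_{i+1}$ is. Hence no $x_i$ is constant, and $\Fb(x_i,x_{i+1})$ is the function field of the curve $\Phi_i=0$.

Let $p^{\delta_i}$ be the inseparable degree of $\mathcal K$ over $\Fb(x_i)$. Inseparable degrees are multiplicative in towers, so
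\[
 p^{\delta_{i+1}-\delta_i}
 =\frac{[\Fb(x_i,x_{i+1}):\Fb(x_{i+1})]_{\mathrm{insep}}}{[\Fb(x_i,x_{i+1}):\Fb(x_i)]_{\mathrm{insep}}}.
\]
The right side depends only on $\Phi_i$, and it is unchanged when an automorphism of $\Fb$ is applied to the coefficients. Thus $\delta_{i+1}-\delta_i$ is an integer $\delta$ independent of $i$. The numerator is at most $\deg_X\Phi$ and the denominator is at most $\deg_Y\Phi$. By \eqref{eq:degcond},
\[
 s-n<\delta<s.
\]
On the other hand, the last equation of \eqref{eq:system} gives $k\delta=\delta_k-\delta_0=j\equiv ks\pmod n$. Since $k<\ell$, it is coprime to $n$, and so $\delta\equiv s\pmod n$. This is a contradiction.
\end{proof}

\section{Subspace growth and the choice of multipliers}\label{sec:growth}

For subspaces $S,V$ of a commutative algebra, $SV$ denotes the span of all products $sv$. Call a nonzero subspace \emph{regular} if it is spanned by units.

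\begin{lemma}[Growth under several subspaces]\label{lem:growth}
Let $S_0,S_1,\ldots,S_{2u}$, where $u\ge1$, be regular subspaces of a finite-dimensional commutative $F$-algebra. Let $U$ be a nonzero subspace with
\[
 \dim S_0U\le K\dim U,\qquad \dim S_iU\le\kappa\dim U\quad(1\le i\le2u).
\]
Then there are a nonzero subspace $V\subseteq U$ and distinct indices $i_1,\ldots,i_u\ge1$ such that
\[
 \dim S_0S_{i_1}\cdots S_{i_u}V\le2K(4\kappa)^u\dim V.
\]
\end{lemma}

\begin{proof}
For any subspace $V'$ put
\[
 \phi(V')=\frac1K\dim S_0V'+\frac1{2u\kappa}\sum_{i=1}^{2u}\dim S_iV'.
\]
Choose a nonzero $V\subseteq U$ minimizing $\theta=\phi(V)/\dim V$. Then $\theta\le2$. Put $\psi(V')=\phi(V')-\theta\dim V'$. This function is invariant under multiplication by units. It vanishes at $V$ and is nonnegative on subspaces of $V$. It is also submodular, because
\[
 S(V'+V'')=SV'+SV'',\qquad S(V'\cap V'')\subseteq SV'\cap SV''.
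\]
For every unit $t$ and every subspace $V'$ we therefore have
\[
 \psi(V'+tV)\le\psi(V')+\psi(tV)-\psi(V'\cap tV)\le\psi(V').
\]
By induction, $\psi(TV)\le0$ for every regular subspace $T$. In particular,
\begin{equation}\label{eq:petridis}
 \dim S_0TV\le2K\dim TV,\qquad \sum_{i=1}^{2u}\dim S_iTV\le4u\kappa\dim TV.
\end{equation}

Start with $T=F$, and repeat the following step $u$ times. At least $u$ indices are still unused, so by \eqref{eq:petridis} one of them satisfies $\dim S_iTV\le4\kappa\dim TV$. Replace $T$ by $S_iT$. At the end, apply the first inequality of \eqref{eq:petridis}.
\end{proof}

We can now show that conjugates of $E$ may be placed in prescribed intervals with little loss of rank. Let $\nu$ be the least integer with $p^\nu\ge16d$.

\begin{proposition}[Rank-preserving multipliers]\label{prop:multipliers}
Let $\tau,w,m,L$ be positive integers with $w\le\tau$, $\tau+mw\le n$ and $2\le L\le\ell$. Let $g\in F[X,Y]$ be nonzero of degree less than $p^\tau$. Put
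\[
 K=\frac{2p^{\tau+\nu m}(d+1)^m}{\rk g},\qquad
 u=\Bigl\lfloor\frac w{2\nu}\Bigr\rfloor,\qquad
 Z=(2p^\tau)^{L+1}p^{n/L}.
\]
Assume that
\begin{equation}\label{eq:prophyp}
 2^u>2K^2,\qquad |A|>p^\tau+Zp^\tau\bigl((d+1)w\bigr)^m,\qquad |B|\ge p^\tau+d.
\end{equation}
Then there are integers
\begin{equation}\label{eq:si}
 \tau+(i-1)w\le s_i<\tau+iw\qquad(1\le i\le m)
\end{equation}
such that the matrix $g\prod_{i=1}^mE^{p^{s_i}}$ on $A\times B$ has rank at least $p^{-\nu m}\rk g$.
\end{proposition}

\begin{proof}
It suffices to prove the conclusion for subsets of $A$ and $B$, and we begin by shrinking both sets. Write
\[
 E=\sum_{k=0}^{d_0}E_k(Y)X^k,\qquad E_{d_0}\ne0,\quad1\le d_0\le d.
\]
Remove the zeros of $E_{d_0}$ from $B$, and remove $0$ from $A$. Let $\mathcal M$ be the span of all monomials
\begin{equation}\label{eq:monomials}
 X^{k_0+k_1p^{s_1}+\cdots+k_mp^{s_m}},
\end{equation}
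where $0\le k_0<p^\tau$, $0\le k_i\le d$ for $i\ge1$, and the $s_i$ range over \eqref{eq:si}. Then $\dim\mathcal M\le p^\tau((d+1)w)^m$.

If an element of $\mathcal M$ has nonempty support of size at most $Z$ in $A$, remove that support from $A$. This lowers the dimension of the restriction $\mathcal M|_A$, so it can happen at most $\dim\mathcal M$ times. When the process stops, we still have $|A|,|B|\ge p^\tau$, and
\begin{equation}\label{eq:support}
 \text{every nonzero function in $\mathcal M|_A$ has support of size greater than $Z$.}
\end{equation}
By Lemma~\ref{lem:ranks}(c), the matrix $g$ on $A\times B$ has rank $\rk g$.

We choose the $s_j$ in turn, losing a factor of at most $p^\nu$ each time. Suppose that $s_1,\ldots,s_{j-1}$ have been chosen, and that
\[
 M=g\prod_{i<j}E^{p^{s_i}}
\]
has rank at least $p^{-\nu(j-1)}\rk g$. We work in the algebra $F^A$, in which the identity function $x$ is a unit. Let $U\subseteq\mathcal M|_A$ be the column space of $M$, and put
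\[
 S_0=\langle x^k:0\le k<p^\tau\rangle.
\]
The space $S_0U$ lies in the span of the monomials \eqref{eq:monomials} with the chosen $s_i$ and with $k_0<2p^\tau$. Hence $\dim S_0U\le2p^\tau(d+1)^m$. Since $p^{-\nu m}\rk g\le\dim U$ and $\rk g\le p^\tau$, this gives
\begin{equation}\label{eq:S0}
 \dim S_0U\le K\dim U,\qquad \dim U\le Kp^\tau.
\end{equation}

Put $s=\tau+(j-1)w$. The candidates for $s_j$ are $\sigma_i=s+\nu(i-1)$ for $1\le i\le2u$, all of which satisfy \eqref{eq:si}. Let $U_i$ be the column space of $E^{p^{\sigma_i}}M$, and put
\[
 y_i=x^{p^{\sigma_i}},\qquad S_i=\langle y_i^k:0\le k<p^\nu\rangle.
\]
If $M_b$ is the column of $M$ indexed by $b$, the corresponding column of $E^{p^{\sigma_i}}M$ is
\[
 \sum_{k=0}^{d_0}E_k(b)^{p^{\sigma_i}}\,y_i^kM_b.
\]
Since $E_{d_0}(b)\ne0$, we obtain $y_i^{d_0}U\subseteq U_i+\sum_{k<d_0}y_i^kU$. Induction on the power of $y_i$ gives
\[
 S_iU\subseteq S_iU_i+\sum_{k<d_0}y_i^kU,
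\]
and therefore
\begin{equation}\label{eq:SiU}
 \dim S_iU\le p^\nu\dim U_i+d\dim U.
\end{equation}

Suppose that every candidate fails, that is, $\dim U_i<p^{-\nu}\dim U$ for all $i$. By \eqref{eq:S0} and \eqref{eq:SiU}, Lemma~\ref{lem:growth} applies with $\kappa=2d$. It gives a nonzero $V\subseteq U$ and distinct $i_1,\ldots,i_u$ with
\[
 \dim S_0S_{i_1}\cdots S_{i_u}V\le2K^2(8d)^up^\tau<(16d)^up^\tau\le p^{\tau+\nu u}.
\]
Fix a nonzero $v\in V$. The $p^{\tau+\nu u}$ monomials
\[
 X^{k_0}Y^{k_1p^{\nu(i_1-1)}+\cdots+k_up^{\nu(i_u-1)}},\qquad 0\le k_0<p^\tau,\quad0\le k_1,\ldots,k_u<p^\nu,
\]
are distinct. Evaluating them at $(x,x^{p^s})$ and multiplying by $v$ gives elements of $S_0S_{i_1}\cdots S_{i_u}V$. So some nonzero linear combination $\Phi$ of these monomials satisfies
\[
 \Phi(x,x^{p^s})\,v=0.
\]
Here $\deg_X\Phi<p^\tau\le p^s$, and $\deg_Y\Phi<p^w\le\min(p^\tau,p^{n-s})$. Lemma~\ref{lem:zeros} with $\Delta=p^\tau$ shows that the support of $v$ has at most $Z$ elements. This contradicts \eqref{eq:support}. Some candidate therefore succeeds, and the induction is complete.
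\end{proof}

\section{Completion of the proofs}\label{sec:completion}

In the proof of Theorem~\ref{thm:rank}, implied constants depend only on $p$ and $d$. We first choose a large constant $C_0=C_0(p,d)$, and then choose $C$ large in terms of $p,d,C_0$.

\subsection{Choice of parameters}

Write
\[
 H=\{z\in F:\Tr(\lambda_iz)=\varepsilon_i\text{ for }1\le i\le J\},
\]
with the $\lambda_i$ linearly independent over $\F_p$. Define $r$ and $c$ by \eqref{eq:rc}. Let $(\mu_h,\beta_h)$, for $1\le h\le r$, list the pairs $(\lambda_i,\beta)$ with $\beta\in\F_p\setminus\{\varepsilon_i\}$. Since $\prod_{\beta\ne\varepsilon}(T-\beta)=(T-\varepsilon)^{p-1}-1$, we have
\begin{equation}\label{eq:indicator}
 (-1)^J\ind_H(z)=\prod_{h=1}^r\bigl(\Tr(\mu_hz)-\beta_h\bigr).
\end{equation}

Put
\[
 w=\lceil C_0\rho/J\rceil,\qquad G=8w,\qquad \tau=r(G+2c),\qquad m=\Bigl\lfloor\frac{n-\tau}w\Bigr\rfloor.
\]
Then $w\ge C_0\sqrt n$, while $r,c=O(n^{1/4})$. For large $C_0$ it follows that $4c\le w$ and $w\le\tau=O(C_0\rho)$. Since $|A|\le p^n$, the hypothesis \eqref{eq:sizes} forces $\rho\le n/C^2$. For large $C$ we thus have $\tau+w\le n$, and so $1\le m\le\sqrt n$.

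Let $t_1,\ldots,t_r$ and $g$ be given by Proposition~\ref{prop:main}. As $rc=O(\sqrt n)$,
\[
 \rk g\ge p^{rG-O(\sqrt n)}=p^{\tau-O(\sqrt n)}.
\]
We check the hypotheses \eqref{eq:prophyp}. The last estimate gives $K=p^{O(\sqrt n)}$, whereas $u\ge C_0\sqrt n/(2\nu)-1$. Hence $2^u>2K^2$ for large $C_0$. Take
\[
 L=\min\bigl(\ell,\lceil\sqrt{n/\tau}\,\rceil\bigr)\ge2.
\]
Then $n/L\le n/\ell+\sqrt{n\tau}$ and $(L+1)(\tau+1)=O(\sqrt{n\tau})$. Also $m\log((d+1)w)=O(\sqrt n\log n)=O(\sqrt{n\tau})$, because $\tau\ge\sqrt n$. Thus the required lower bounds for $|A|$ and $|B|$ are at most $p^{n/\ell+O(\sqrt{n\tau})}$ and $p^{O(\tau)}$. They follow from \eqref{eq:sizes} when $C$ is large.

Proposition~\ref{prop:multipliers} now supplies $s_1,\ldots,s_m$ satisfying \eqref{eq:si} for which, on $A\times B$,
\begin{equation}\label{eq:lower}
 \rk\Bigl(g\prod_{i=1}^mE^{p^{s_i}}\Bigr)\ge p^{rG-O(\sqrt n)}.
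\end{equation}

\subsection{The block expansion}

Put $m'=m+2r=O(\sqrt n)$. Let $k_0<k_1<\cdots<k_{m'-1}$ be the sequence
\[
 t_1+c,\ t_1+G,\ \ldots,\ t_r+c,\ t_r+G,\ s_1,\ \ldots,\ s_m,
\]
and set $k_{m'}=k_0+n$. The blocks
\[
 \mathcal B_i=\{t\in\mathbb Z:k_{i-1}-c<t\le k_i-c\}\qquad(1\le i\le m')
\]
together form a complete system of residues modulo $n$.

Call an index $i$ \emph{long} if $k_i=t_j+G$ for some $j$, and \emph{short} otherwise. For a long index, $k_i-k_{i-1}=G-c$. For a short index, $k_i-k_{i-1}\le3w$. Indeed, \eqref{eq:tj}, \eqref{eq:si} and the definition of $m$ give
\begin{align*}
 (t_{j+1}+c)-(t_j+G)&<4c,& s_1-(t_r+G)&<w+2c,\\
 s_{i+1}-s_i&<2w,& k_{m'}-s_m&<2w+2c.
\end{align*}

For $1\le i\le m'$ and $\mathcal S\subseteq\{1,\ldots,r\}$, define
\[
 \Theta_{i,\mathcal S}=E^{p^{k_i}}\prod_{h\in\mathcal S}\ \sum_{t\in\mathcal B_i}(\mu_hf)^{p^t}.
\]
Since $r<p^c$, this is a polynomial divisible by $E$. It is the $p^{k_{i-1}-c}$th power of a polynomial of degree at most $dp^{k_i-k_{i-1}+c}$. Consequently
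\begin{equation}\label{eq:theta}
 \rk\Theta_{i,\mathcal S}\le
 \begin{cases}
  d+1,&\mathcal S=\varnothing,\\
  2dp^{4w},&i\text{ short},\\
  2dp^{G},&i\text{ long}.
 \end{cases}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Put $P=\prod_{i=1}^{m'}E^{p^{k_i}}$, so that $\rk P\le(d+1)^{m'}=p^{O(\sqrt n)}$. Split each trace in \eqref{eq:indicator} into its sums over the blocks, and expand the product. On $A\times B$ this gives
\begin{equation}\label{eq:expansion}
 (-1)^JPI=\sum_{\varphi}\ \prod_{\varphi(h)=0}(-\beta_h)\ \prod_{i=1}^{m'}\Theta_{i,\varphi^{-1}(i)},
\end{equation}
where $\varphi$ runs over all maps $\{1,\ldots,r\}\to\{0,1,\ldots,m'\}$. The identity also holds at the zeros of $E$, where both sides vanish.

Consider first the maps $\varphi$ that are bijections onto the $r$ long indices. If $k_i=t_j+G$ and $\varphi(h)=i$, then \eqref{eq:W} shows that
\[
 E^{p^{t_j+c}}\,\Theta_{i,\{h\}}=W_{\mu_h}^{\,p^{t_j}}.
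\]
The factors $E^{p^{t_j+c}}$ are supplied by short indices; for $j=1$ we use $E^{p^{k_{m'}}}=E^{p^{k_0}}$ on $F\times F$. By \eqref{eq:g}, these maps contribute exactly
\[
 g\prod_{i=1}^mE^{p^{s_i}}
\]
to \eqref{eq:expansion}.

Every other $\varphi$ takes at most $r-1$ long values, and at most $r$ values in all. Since $4w\le G$, the bounds \eqref{eq:theta} show that its term has rank at most
\[
 (d+1)^{m'}(2d)^rp^{(r-1)G+4w}=p^{rG-4w+O(\sqrt n)}.
\]
The number of terms is at most $(m'+1)^r=p^{O(\sqrt n)}$. Combining these estimates with \eqref{eq:lower}, we obtain
\[
 \rk P\cdot\rk I\ge p^{rG-O(\sqrt n)}-p^{rG-4w+O(\sqrt n)}.
\]
For large $C_0$, the inequality $w\ge C_0\sqrt n$ makes the second term at most half of the first. As $rG\ge8C_0\rho$ and $\rho\ge\sqrt n$, it follows that
\[
 \rk I\ge p^{rG-O(\sqrt n)}\ge p^\rho.
\]
For the last assertion of the theorem, take $I$ to be zero at the zeros of $E$.
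\end{proof}

\subsection{The Ramsey theorem and the applications}

Below we use Theorem~\ref{thm:rank} with $J=1$ and $\rho=\sqrt n$.

\begin{proof}[Proof of Theorem~\ref{thm:ramsey}]
Take $f=1/(X+Y)$, and let $H$ be either trace fiber. This gives the first assertion. Taking $A=B$ gives (i) and the upper bound in (ii).

For the lower bound, let $F_0$ be the subfield of order $2^{n/\ell}$. Choose $\lambda\ne0$ with $\Tr(\lambda F_0)=\{0\}$. For distinct $x,y\in\lambda^{-1}F_0$ we have $(x+y)^{-1}\in\lambda F_0$. Hence $\lambda^{-1}F_0$ is an independent set.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:maps}]
The given set lies in $L_1(a_0)+L_1(V)+L_2(F)$. It is therefore enough to show that every linear functional $\zeta:F\to\F_p$ that is constant on the set vanishes on $L_1(V)$ and on $L_2(F)$. Write
\[
 \zeta(L_1(x))=\Tr(\alpha x),\qquad \zeta(L_2(x))=\Tr(\beta x).
\]
If $\beta\ne0$, then $f=\alpha(X-Y)+\beta/(X-Y)$ is admissible of degree at most two. Theorem~\ref{thm:rank}, with $A=a_0+V$ and $B=V$, shows that $\Tr(\alpha x+\beta x^{-1})$ takes every value on the nonzero elements of $a_0+V$. This is a contradiction, so $\beta=0$. Then $\Tr(\alpha x)$ is constant on those elements. Their affine hull is $a_0+V$, and so $\Tr(\alpha V)=\{0\}$.
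\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:thomason}]
The function $f=(XY+X+a)/(X+Y)$ is admissible. Remove $\infty$ from a transitive subtournament, and split the remaining vertices into an initial half $A$ and a final half $B$. Then $\Tr f$ vanishes on $A\times B$, and Theorem~\ref{thm:rank} gives the bound.
\end{proof}

\section{Concluding remarks}

The exponent $3/4$ is the result of two square roots. Balancing the number of blocks against their length produces degrees $p^{O(\sqrt n)}$, and Lemma~\ref{lem:zeros} turns a degree $p^\tau$ into about $p^{\sqrt{n\tau}}$ solutions. We do not expect this exponent to be optimal. For prime $n$, comparison with a random Cayley graph suggests that the cliques of $\Gamma_n$ have size polynomial in $n$.

For even $n$ our bound is no better than $\sqrt q$. This is unavoidable for $\Gamma_n$ by Theorem~\ref{thm:ramsey}(ii). It may be avoidable for other admissible functions, including the one that defines Thomason's graph. To decide this one would have to determine when the conjugates of $f$ over a subfield can cancel each other's poles.

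The method uses the fact that the trace is a \emph{sum} of conjugates, so that the ranks of the blocks add. A multiplicative character is a product of conjugates, and our argument says nothing about Conjecture~\ref{conj:paley} itself. Nor does it give cancellation: we show that $\Tr f$ takes every value on $A\times B$, but not that the values are equidistributed. It remains open whether
\[
 \sum_{\substack{a\in A,\ b\in B\\ a\ne b}}(-1)^{\Tr((a+b)^{-1})}=o(|A||B|)
\]
for prime $n$ and all $A,B\subseteq\F_{2^n}$ of size at least $2^{\varepsilon n}$.

\begin{thebibliography}{99}

\bibitem{BRSW}
B.~Barak, A.~Rao, R.~Shaltiel and A.~Wigderson, \emph{2-source dispersers for $n^{o(1)}$ entropy, and Ramsey graphs beating the Frankl--Wilson construction}, Ann. of Math. (2) \textbf{176} (2012), 1483--1543.

\bibitem{BK}
E.~Ben-Sasson and S.~Kopparty, \emph{Affine dispersers from subspace polynomials}, SIAM J. Comput. \textbf{41} (2012), 880--914.

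\bibitem{BGT}
E.~Breuillard, B.~Green and T.~Tao, \emph{Suzuki groups as expanders}, Groups Geom. Dyn. \textbf{5} (2011), 281--299; arXiv:1005.0782.

\bibitem{Co}
A.~Cochrane, \emph{Breaking the square-root barrier for Paley cliques and bilinear character sums}, arXiv:2612.36673.

\bibitem{FG}
X.~Feng and G.~Gong, \emph{On algebraic immunity of trace inverse functions over finite fields with characteristic two}, Cryptology ePrint Archive, Paper 2013/585.

\bibitem{FW}
P.~Frankl and R.~M. Wilson, \emph{Intersection theorems with geometric consequences}, Combinatorica \textbf{1} (1981), 357--368.

\bibitem{HP}
B.~Hanson and G.~Petridis, \emph{Refined estimates concerning sumsets contained in the roots of unity}, Proc. London Math. Soc. (3) \textbf{122} (2021), 353--358.

\bibitem{HX}
H.~D.~L. Hollmann and Q.~Xiang, \emph{Kloosterman sum identities over $\F_{2^m}$}, Discrete Math. \textbf{279} (2004), 277--286.

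\bibitem{KB}
N.~Kolomeec and D.~Bykov, \emph{On the image of an affine subspace under the inverse function within a finite field}, arXiv:2206.14980.

\bibitem{Lec}
C.~Lecouvey, \emph{Pl\"unnecke and Kneser type theorems for dimension estimates}, arXiv:1109.0134.

\bibitem{Le}
M.~Lewko, \emph{The Vinogradov system in finite fields and two-source extractors with arbitrarily small min-entropy rate}, arXiv:2611.34837.

\bibitem{XLi}
X.~Li, \emph{Two source extractors for asymptotically optimal entropy, and (many) more}, Proc. 64th IEEE Symposium on Foundations of Computer Science (2023), 1271--1281.

\bibitem{YLi}
Y.~Li, \emph{A moment proof of the Hollmann--Xiang conjectures on Kloosterman polynomials}, arXiv preprint, November 2026.

\bibitem{LN}
R.~Lidl and H.~Niederreiter, \emph{Finite Fields}, 2nd ed., Cambridge University Press, 1997.

\bibitem{Ma}
S.~Mattarei, \emph{Inversion and subspaces of a finite field}, arXiv:1311.3644.

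\bibitem{NGG}
Y.~Nawaz, G.~Gong and K.~C. Gupta, \emph{Upper bounds on algebraic immunity of Boolean power functions}, Fast Software Encryption 2006, Lecture Notes in Comput. Sci. \textbf{4047}, 375--389.

\bibitem{Pe}
G.~Petridis, \emph{New proofs of Pl\"unnecke-type estimates for product sets in groups}, Combinatorica \textbf{32} (2012), 721--733.

\bibitem{Th}
A.~Thomason, \emph{A Paley-like graph in characteristic two}, J. Comb. \textbf{7} (2016); arXiv:1509.05198.

\end{thebibliography}

\end{document}
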